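\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}\def\calO{\mathcal{O}}\def\calG{\mathcal{G}}
\def\calS{\mathcal{S}}\def\calB{\mathcal{B}}\def\VV{\mathbb{V}}\def\rmH{\mathrm{H}}
\def\triplef{\underline{\mathbf{f}}}\def\Wt{\widetilde{W}}
\def\Acris{\mathrm{A}_{\mathrm{cris}}}\def\Bp{\mathrm{B}^{+}_{\mathrm{cris}}}
\def\bal{\mathrm{bal}}\def\unb{\mathrm{unb}}\def\ad{\mathfrak{sl}(V_3)}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}
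\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title[Yoshida lifts and triple products]{Yoshida lifts, diagonal cycles and the Bloch--Kato conjecture for balanced triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the rank $0$ case of the Bloch--Kato conjecture for the triple product of newforms of trivial character and arbitrary balanced weights, at every good prime $p\geq5$ where the Hecke polynomials have distinct roots. We assume neither ordinarity nor any condition on the Galois images. The proof combines a reciprocity law for diagonal cycles on Siegel threefolds with a deformation argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\triplef=(f_1,f_2,f_3)$ consist of three newforms of trivial character, arbitrary levels $N_i$ and weights $k_i=2m_i+2$. Put $N=N_1N_2N_3$. We suppose that the weights are \emph{balanced}: each is smaller than the sum of the other two. Fix a prime $p$ and an isomorphism $\overline{\QQ}_p\cong\mathbf{C}$. Let $(\rho_i,V_i)$ be the $p$-adic Galois representation of $f_i$, twisted so that its determinant is the cyclotomic character $\chi$. The representation
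\[V(\triplef)=V_1\otimes V_2\otimes V_3(-1)\]
is symplectic, and corresponds to the centre $s_0=(k_1+k_2+k_3)/2-1$ of the triple product $L$-function. In analytic rank $0$, Bloch and Kato predict the following.

\begin{conj}\label{conj}
If $L(f_1\otimes f_2\otimes f_3,s_0)\neq0$, then $\rmH^1_f(\QQ,V(\triplef))=0$.
\end{conj}

Liu \cite{Liu1,Liu2} proved analogous statements for twisted triple products of elliptic curves, by level raising at inert primes. Wang \cite{Wang} took up Conjecture \ref{conj} in weight $(2,2,2)$ by the same method. There the singular quotient at a level raising prime has rank $3$, while the Gross--Schoen cycle supplies only one class. The conjecture is left open in \cite{Wang}, even for large residual images (Conjectures 1 and 5.4 there).

\subsection{Main results}
\begin{thm}\label{main}
Let $\triplef$ have balanced weights. Suppose that $p\nmid 6N$ and that $a_p(f_i)^2\neq4p^{k_i-1}$ for $i=1,2,3$. Then Conjecture \ref{conj} holds.
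\end{thm}

The condition on $a_p(f_i)$ is automatic if $k_i=2$, by \cite{CE}, and also if $p$ is unramified in the Hecke field of $f_i$. So the theorem covers all but finitely many $p$ for every balanced triple, and every $p\nmid6N$ in weight two. The forms may be non-ordinary, residually reducible, of CM type, or twists of one another.

The proof has two parts. Let $f$ be a form of weight greater than $k_1+k_2$ on the definite quaternion algebra attached to $\triplef$. The representation $V_f$ occurs in a Siegel threefold through the Yoshida lift of $(f,f_3)$. A product of modular curves in this threefold then gives a class in $\rmH^1_f(\QQ,V_1\otimes V_2\otimes V_f(-1))$. Our \emph{reciprocity law}, Theorem \ref{recip}, computes a component of its Bloch--Kato logarithm. The answer is a period which is non-zero when $f$ is $p$-adically close to $f_3$.

Next we deform $f_3$ over a polydisc, using the weight and finitely many Taylor--Wiles primes. If the Selmer group were non-zero, it would remain non-zero along a hypersurface. At points of large integral weight on this hypersurface, the reciprocity law would force a second Selmer group to have dimension at least $2$. For suitable Taylor--Wiles primes that happens only in codimension at least $2$, which is a contradiction.

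\subsection{The symmetric cube motive}
Taking three equal forms gives the following.

\begin{cor}\label{cube}
Let $f$ be a newform of level $\Gamma_0(N)$ and weight $k$. Let $p\nmid6N$ satisfy $a_p(f)^2\neq4p^{k-1}$. If $L(\Sym^3f,3k/2-1)L(f,k/2)\neq0$, then $\rmH^1_f(\QQ,\Sym^3V_f(-1))=0$.
\end{cor}

This is stated in \cite[Theorem 5]{Wang} for $k=2$, with surjective residual representation and a freeness hypothesis. We do not use the reciprocity law \cite[Theorem 4]{Wang} on which that statement rests, and it appears to need correction. Indeed, for three equal forms the diagonal class is alternating in three copies of a module of rank $2$, so it vanishes. For $k=2$, Sweeting \cite{Sw2} proves a theorem which needs no condition on $L(f,1)$, under local and residual hypotheses.

\subsection{Related work and remaining cases}
The diagonal cycle for $\mathrm{GSp}_4\times\mathrm{GL}_2\times\mathrm{GL}_2$ is studied by Loeffler--Zerbes \cite{LZ} for non-endoscopic representations. The complex analogue of our factorization of periods is due to B\"ocherer, Furusawa and Schulze-Pillot \cite{BFS}. Ichino--Prasanna \cite{IP} use a theta lift to $\mathrm{GSp}_4$ to produce cycles in a definite Rankin--Selberg setting, and Castella--Do \cite{CD} also reach a definite setting through a larger group. Our periods are versions of those of Greenberg--Seveso \cite{GS} and Hsieh \cite{Hs}. The use of depleted primitives follows Darmon--Rotger \cite{DR}. Patching with ultrafilters is due to Scholze, and we use it in the manner of Pan, Newton--Thorne \cite{NT} and Sweeting \cite{Sw1}. We do not treat $p\mid6N$, non-trivial characters or unbalanced weights.

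\subsection{Notations and conventions}
The coefficient field $E/\QQ_p$ is finite and is enlarged when needed. Its ring of integers is $\calO$, and $\val(p)=1$. Period rings are tensored with $\calO$. We write $D(V)=D_{\mathrm{cris}}(V)$, with Frobenius $\varphi$. The \emph{jumps} of $V$ are those of the Hodge filtration, so $\QQ_p(-1)$ has jump $1$. Let $S$ be the set of primes dividing $Np$, and let $G_S$ be the Galois group of $\QQ$ with ramification restricted to $S$ and $\infty$. From now on the hypotheses of Theorem \ref{main} hold and $L(f_1\otimes f_2\otimes f_3,s_0)\neq0$.

\section{Quaternionic forms and period integrals}
\subsection{Summands of the triple product}
Call an irreducible summand \emph{large} if its dimension is at least $4$.

\begin{lemma}\label{summands}
The irreducible summands of $V(\triplef)$ which are not large have zero Selmer group. Suppose there is a large summand. After permuting and twisting the forms we may assume that either $W=V_1\otimes V_2(-1)$ is irreducible, or $f_1=f_2$ and $W=\Sym^2V_1(-1)$ is irreducible. Then $M=W\otimes V_3$ is multiplicity free and contains all large summands. Every large summand $M'$ satisfies $\ad M'=M$.
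\end{lemma}
\begin{proof}
Call two forms related if they are twists of each other or have CM by the same field. Ribet's description of the Galois images gives the following cases.
\begin{itemize}
\item No two forms are related. Then $V(\triplef)$ is irreducible.
\item Only $f_1$ and $f_3$ are related. Then $V_1\otimes V_2$ is irreducible, and $V(\triplef)$ is a sum of terms $V_2\otimes V'$ with $V'$ irreducible and automorphic of dimension at most $3$. A term is irreducible or is a sum of two representations induced from Hecke characters.
\item All are related, without CM. Moving a quadratic twist to $f_3$, we get $f_1=f_2$. The summands are twists of $\Sym^3V_1$, $V_1$ and $V_1$.
\item All have CM by one field. There are four summands, induced from Hecke characters.
\end{itemize}
The $L$-function of each summand is holomorphic at the centre, hence non-zero there. The summands which are not large come from newforms, so Kato's theorem \cite[Theorem 14.2]{Ka} applies to them.

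A large summand occurs once in $M$, because the highest jump of $M$ is simple. A two-dimensional summand $M'$ occurs once, because $\dim\Hom_{G_\QQ}(M'\otimes V_3^\vee,W)\leq1$.

Let $M'$ be large and put $M''=\ad M'$. Then $M'+M''=M$, since $W$ is irreducible. If $M''\neq M$, the sum is direct, and every invertible element of $\ad$ interchanges $M'$ and $M''$. This is impossible, since the product of two such elements can be a third.
\end{proof}

We assume from now on that there is a large summand, and fix $W$ and $M$. We write $\langle\ ,\ \rangle:M\times M\to E(1)$ for the symplectic pairing.

\subsection{Forms and distributions}
By \cite{HK,Pra} there is a definite quaternion algebra $B$, split outside $N$, with the following property. The $f_i$ transfer to representations $\pi_i$ of $G=B^\times/\QQ^\times$, and the trilinear period is non-zero on some vectors which are spherical outside $N$. Fix a maximal order $R\subset B$ and a high power $N'$ of $N$. Let $\Phi$ be the characteristic function of the elements of $\widehat R$ which are invertible scalars modulo $N'$. The units among them define a level $K\subset G(\mathbf{A}_f)$.

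Integrals over $G(\QQ)\backslash G(\mathbf{A}_f)$ give volume $1$ to the level in use. Finite subgroups of $G(\QQ)$ have order prime to $p$. Hence these integrals preserve integrality, and modules of forms depend exactly on their coefficients.

Let $\mathcal{A}_m$ be the space of functions on the primitive vectors of $\ZZ_p^2$ which are homogeneous of degree $2m$ and analytic on residue classes. The group $\mathrm{PGL}_2(\ZZ_p)$ acts by $(kF)(v)=\det(k)^mF(k^{-1}v)$. Let $S^\dagger_m(K)$ be the $\calO$-module of forms with values in the unit ball of the dual of $\mathcal{A}_m$. For an integer $m\geq0$, define $S_m(K)$ in the same way using polynomials. These are the classical forms of weight $2m+2$.

The operators $T_\ell$ for $\ell\neq p$ act by translation. An eigenform $f$ has a Galois representation $V_f$ of determinant $\chi$, on which arithmetic Frobenius at $\ell$ has trace $T_\ell$. Put
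\[(T_pf)(x)(F)=\textstyle\sum_hf(xh)(F\circ h),\]
where $h$ runs over $p+1$ integral coset representatives of determinant $p$. The same formula, with $F$ extended by zero, defines a compact operator $U_p$ on $S^\dagger_m(K)$. If $U_pf=\alpha f$, then the restriction of $f$ to polynomials has $T_p$-eigenvalue $\alpha+p^{2m+1}/\alpha$. The control theorem identifies the part of slope less than $2m+1$ with the corresponding classical forms of Iwahori level.

Let $\alpha_i$ be a root of $X^2-a_p(f_i)X+p^{k_i-1}$ with $\val(\alpha_i)\leq(k_i-1)/2$. Take $\alpha_1=\alpha_2$ if $f_1=f_2$. Put $t_i=p^{m_i}/\alpha_i$, which has complex absolute value $p^{-1/2}$. Each $f\in\pi_i^K$ lifts uniquely to a form $\mu_f$ with $U_p\mu_f=\alpha_i\mu_f$, whose values extend to locally analytic functions. View $x_p$ as a vertex of the Bruhat--Tits tree. The eigenvalue equation then reads:
\begin{equation}\label{move}
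\parbox{0.8\linewidth}{passing to an adjacent vertex multiplies $\mu_f$ by $t_i^{-1}$ on the ends in that direction, and by $t_i$ on the other ends.}
\end{equation}

\subsection{Period integrals}
Consider the invariant function
\[F_m(a,b,v)=\det(a,b)^{m_1+m_2-m}\det(v,a)^{m+m_1-m_2}\det(v,b)^{m-m_1+m_2}.\]
For $m=m_3$ it is a polynomial, and the trilinear period is $I(f',f'',f)=\int(f'\otimes f''\otimes f)(F_{m_3})\,dx$.

For a finite set $Q$ of primes outside $S$, let $K_Q\subset K$ consist of the elements which are diagonal modulo each $q\in Q$. Put $h_1=(\mathrm{diag}(q,1))_{q\in Q}$ and $h_2=(\mathrm{diag}(1,q))_{q\in Q}$. For $f'\in\pi_1^K$, $f''\in\pi_2^K$ and $f\in S_m(K_Q)$ with $m\geq m_3$, set
\[J_i=\int\bigl(\mu_{f'}(xh_1)\otimes\mu_{f''}(xh_2)\otimes f(x)\bigr)\bigl(F_m\cdot\mathbf{1}_{\val\det(a,b)=i}\bigr)\,dx.\]

\begin{lemma}\label{tree}
\begin{enumerate}
\item If $T_pf=p^mcf$, then
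\[\sum_{i\geq0}J_iX^i=J_0\,\frac{(1-t_1^2X)(1-t_2^2X)}{1-ct_1t_2X+pt_1^2t_2^2X^2}.\]
\item If $Q=\emptyset$ and $f\in\pi_3^K$, this function takes the value $I=I(f',f'',f)$ at $X=1$.
\item In that case let $\Delta$ be the integral of $F_{m_3}$ against $\mu_{f'}\otimes\mu_{f''}\otimes\mu_f$ over the triples which are distinct in $\mathbf{P}^1(\mathbf{F}_p)$. If $I\neq0$, then $\Delta\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $\val\det(a,b)$ is the distance from the vertex to the geodesic joining $a$ and $b$. Put $t=t_1t_2$ and $s=t_1/t_2+t_2/t_1$. Summing over pairs of adjacent vertices in two ways and using \eqref{move}, we find
\[cJ_0=t^{-1}J_1+sJ_0,\qquad cJ_i=t^{-1}J_{i+1}+(p-\delta_{i1})tJ_{i-1}\quad(i\geq1).\]
This gives (1). The same count gives $cI=(s+(p-1)t)J_0+(t^{-1}+pt)(I-J_0)$, whence (2).

For (3), write $I=\Delta+R_1+R_2+R_3+Z$. In $R_i$ the $i$-th end is alone in its residue class and the other two share one. In $Z$ all three share a class. Moving to the adjacent vertex gives
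\[R_3=\frac{t_1t_2}{t_3}(\Delta+R_3),\qquad Z=t_1t_2t_3\Bigl((p-2)\Delta+(p-1)\sum R_i+pZ\Bigr),\]
and similarly for $R_1$ and $R_2$. Neither $t_1t_2/t_3$ nor $pt_1t_2t_3$ has absolute value $1$. So $\Delta=0$ would imply $I=0$.
\end{proof}

Let $f'$ and $f''$ run over real orthonormal bases of $\pi_1^K$ and $\pi_2^K$. Fix a real, $p$-integral $f^B\in\pi_3^K$ with $\sum I(f',f'',f^B)^2\neq0$. We define
\[P(f)=\sum_{f',f''}I(f',f'',f^B)\,J_0(f',f'',f).\]

\subsection{Theta series}
Given $x,y\in G(\mathbf{A}_f)$, choose lifts to $B^\times(\mathbf{A}_f)$, and $u\in\QQ_{>0}$ with $u\Nm(x)/\Nm(y)\in\widehat\ZZ^\times$. Moving $x_p$ in its coset, we arrange that the $p$-component of this unit is $1$. Write $\xi'=x_p^{-1}\xi y_p$ for $\xi\in B$. Let $i\in\{1,2\}$. Let $\Xi$ be a locally analytic function on the primitive matrices of $\mathrm{M}_2(\ZZ_p)$, homogeneous of degree $2m_i$ and extended by zero. Then
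\[\vartheta_\Xi(x,y)=\sum_{\xi\in B}\Phi(x^{-1}\xi y)\,\Xi(\xi')\,q^{u\Nm(\xi)}\]
is a $p$-adic modular form of weight $k_i$ and level $\Gamma_0(N'')$, for a fixed high power $N''$ of $N$. We parametrize primitive matrices of rank $1$ by $v\mapsto\det(a',v)a$, so that $\Xi$ restricts to a function of $(a,a')$.

Put $Y=Y_1(N'')$. Choose a polynomial $\tau_i$ in $U_p$ and the good Hecke operators which projects onto the generalized $(f_i,\alpha_i)$-eigenspace in each of three finite-dimensional modules: the ordinary forms of weight $k_i$, the group $\rmH^1_{\mathrm{rig}}(Y^{\mathrm{ord}},\Sym^{2m_i})$, and the module $\calB_0$ of the next proof.

\begin{lemma}\label{theta}
There is a constant $c_i\neq0$ such that
\[\lim_{J\to\infty}\alpha_i^{-J}a_{p^J}(\tau_i^2\vartheta_\Xi(x,y))=c_i\sum_f(\mu_f(x)\otimes\mu_f(y))(\Xi),\]
where $f$ runs over the orthonormal basis of $\pi_i^K$. The convergence is uniform for bounded $\Xi$ of fixed radius of analyticity.
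\end{lemma}
\begin{proof}
Let $\calB$ be the Banach space of equivariant families $(\Xi_{x,y})$ of that radius. It maps to $q$-series by $\iint\vartheta_{\Xi_{x,y}}(x,y)$. A primitive matrix with determinant divisible by $p$ has a unique left factor and a unique right factor of determinant $p$, up to units. This gives commuting operators $U^L$ and $U^R$ on $\calB$, both lifting $U_p$. Eichler's relations lift the other Hecke operators to either variable.

Up to change of basis, $U^LU^R$ substitutes $(\xi_{11},p\xi_{12},p\xi_{21},p^2\xi_{22})$ in a homogeneous function. So it is compact. Its part $\calB_0$ of slope at most $2\val(\alpha_i)$ is finite-dimensional and independent of the radius. The complement does not contribute to the limit.

Filter $\calB$ by powers of $\det$. The $j$-th graded piece is dual to the forms of weight $m_i-j$ in both variables, and $U^L,U^R$ are dual to $p^jU_p$. Suppose $(f_i,\alpha_i)$ occurs there with $j\geq1$. Its slope forces $j\leq m_i$, and the control theorem makes it classical of weight $k_i-2j$. This contradicts strong multiplicity one.

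So the system occurs only for $j=0$, and semisimply, because the Hecke polynomial has distinct roots. Thus the limit exists, kills $\det\cdot\calB$, and is an eigenvector in both variables. It is therefore a combination of the $\mu_f\otimes\mu_{\tilde f}$. To find the coefficients, take for $\Xi$ the matrix coefficients of $\Sym^{2m_i}$ and pair with $f\otimes\tilde f$. By the theory of Brandt matrices the series is a non-zero constant times
\[\delta_{f,\tilde f}\sum_{(n,N)=1}\bigl(a_n(f_i)-p^{k_i-2}a_{n/p^2}(f_i)\bigr)q^n.\]
For $f=\tilde f$ its limit is $(1-t_i^2)/(1-pt_i^2)\neq0$.
\end{proof}

\section{Yoshida lifts and the reciprocity law}
In this section we fix an integer $m>m_1+m_2+1$. Put
\[d=2m+1,\qquad\Wt=W(-m),\qquad\gamma=p^{m+1}t_1t_2.\]
The jumps of $\Wt$ lie strictly between $0$ and $d$, and $\gamma$ has absolute value $p^{(d-1)/2}$.

\subsection{A functional on the product of modular curves}
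Let $\calS$ be the local system $\Sym^{2m_1}\boxtimes\Sym^{2m_2}(m_1+m_2-m+1)$ on $Y^2$. On the ordinary locus we use the canonical bases $\omega_i,\eta_i$ of the de Rham cohomology of the two elliptic curves. Put $\theta_i=q_i\,d/dq_i$.

As in \cite{Col}, integration by parts reduces a $2$-form with values in $\calS$ to a $p$-adic modular form $Z$ of weight $(k_1,k_2)$. This form is the coefficient of $\omega_1^{2m_1}\omega_2^{2m_2}$, plus terms obtained by applying $\theta_1$ or $\theta_2$. The reduction preserves overconvergence. It takes exact forms to series $\theta_1^{k_1-1}Z_1+\theta_2^{k_2-1}Z_2$, with $Z_1,Z_2$ of weights $(2-k_1,k_2)$ and $(k_1,2-k_2)$. Define
\[\lambda(Z)=\lim\alpha_1^{-J_1}\alpha_2^{-J_2}a_{p^{J_1},p^{J_2}}(\tau_1^2\tau_2^2Z)\]
whenever the limit exists. Here $J_1,J_2\to\infty$ with $J_1(k_1-1)-J_2(k_2-1)$ bounded. Then $\lambda\varphi=\gamma\lambda$.

\begin{lemma}\label{lambda}
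The functional $\lambda$ vanishes on exact forms of the $p$-adically completed de Rham complex, and is defined on overconvergent forms. On $\rmH^2_{\mathrm{dR}}(Y^2,\calS)$ it factors through a Galois equivariant quotient $\rmH^2(Y^2,\calS)\to\Wt$. It is non-zero on the last step of the Hodge filtration of $D(\Wt)$.
\end{lemma}
\begin{proof}
For $\theta_1^{k_1-1}Z_1$, the expression defining $\lambda$ contains the bounded factor $p^{J_1(k_1-1)}\alpha_1^{-J_1}\alpha_2^{-J_2}$. If $\alpha_2$ is a unit, this factor tends to $0$. Otherwise $\tau_2$ kills the ordinary forms, so $U_p^{J_2}\tau_2Z_1\to0$ by Hida theory in the second variable. The term $Z_2$ is symmetric.

By \cite{Col}, the image of $\tau_i$ in rigid cohomology is represented by classical eigenforms. So if $Z$ is overconvergent, then $\tau_1\tau_2Z$ is a sum of products of such eigenforms and of an exact form. Hence $\lambda(Z)$ exists, and on cohomology $\lambda=\lambda_1\otimes\lambda_2$. Here $\lambda_i$ is the first Fourier coefficient of the $\alpha_i$-component.

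Frobenius has distinct eigenvalues on $D(V_i)$, so $\lambda_i$ factors through one copy of $V_i$. It is non-zero on $f_i$. If $f_1=f_2$, then $\lambda_1\otimes\lambda_1$ factors through the symmetric square.
\end{proof}

Let $\Wt^\circ\subset\Wt$ be the image of integral cohomology.

\subsection{Yoshida lifts}
The polynomial
\[\mathsf{P}(\xi,\zeta)=\det(\bar\xi v,\bar\zeta v)^{m-m_3}\det\bigl(v',(z_1\bar\xi+z_2\bar\zeta)v\bigr)^{2m_3}\]
is pluriharmonic in $(\xi,\zeta)\in\mathrm{M}_2\times\mathrm{M}_2$. It has degree $2m$ in $v$ and $2m_3$ in $v'$. For $f\in S_m(K_Q)$ put
\begin{multline*}
\Theta(f)=\iint\sum_{\xi,\zeta\in B}\Phi(h_1^{-1}x^{-1}\xi y)\,\Phi(h_2^{-1}x^{-1}\zeta y)\\
\times\bigl(f(x)\otimes f^B(y)\bigr)(\mathsf{P}(\xi',\zeta'))\,q_1^{u\Nm\xi}q_0^{u\tr\xi\bar\zeta}q_2^{u\Nm\zeta}\,dx\,dy,
\end{multline*}
where $u$ belongs to the pair $(xh_1,y)$, and hence also to $(xh_2,y)$.

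This is a Yoshida lift \cite{Yo}. It is a Siegel cusp form of weight $\Sym^{2m_3}\otimes\det^{m-m_3+2}$ with $p$-integral coefficients, unramified outside $N$ and $Q$. If $f$ is an eigenform, its spinor Hecke polynomials are those of $(V_f\oplus V_3)(-m-1)$.

At $q\in Q$ each of the two Schwartz functions is a translate of the spherical one under the orthogonal similitude group. So $\Theta(f)$ is fixed by the level group of $Y^2$, whatever $Q$ is. Adjoin a small principal congruence subgroup of level prime to $p$ to this group, and let $X$ be the resulting Siegel threefold. It is a geometrically connected fine moduli space, with a map $\iota:Y^2\to X$.

Let $\VV$ be the local system of highest weight $(m-1+m_3,m-1-m_3)$ on $X$, pure of weight $2m-2$. Since $m-1\geq m_1+m_2\geq m_3\geq|m_1-m_2|$, the branching law gives a non-zero map $\mathrm{br}:\iota^*\VV\to\calS$. We scale it to be integral and include it in the notation $\iota^*$. We use four known facts.
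\begin{enumerate}
\item[(a)] The jumps of $\rmH^*(X,\VV)$ lie in $\{0,m-m_3,m+m_3+1,d\}$. The space $\Fil^d\rmH^3_{\mathrm{dR}}$ consists of the Siegel forms of the above weight \cite[VI.5]{FC}.
\item[(b)] If $\Pi$ is a holomorphic Yoshida lift of $(f,f_3)$, the $\Pi^\infty$-isotypic part of interior cohomology is a sum of copies of $V_f(-m-1)$ \cite{Wei}.
\item[(c)] At a good prime $\ell$, Frobenius satisfies the spinor Hecke polynomial. This is an identity of correspondences \cite[VII.4]{FC}, so it holds on integral cohomology.
\item[(d)] The cohomology of $\VV$, absolute or relative to $Y^2$, is cut out of that of Kuga families. After an unramified base change these have compatible smooth compactifications at $p$ with normal crossing boundary \cite{FC,Lan}. So this cohomology is crystalline. The period map of \cite{Bei} takes integral log crystalline classes into integral \'etale cohomology tensored with $\Acris$.
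\end{enumerate}

\subsection{Diagonal cycle classes}
Fix $\ell\notin S$. Let $r(T)$ be the resultant of the characteristic polynomials of Frobenius at $\ell$ on $W$ and on $(V\oplus V_3)(-1)$, where $V$ has trace $T$ and determinant $\ell$. It does not depend on $m$. By purity it is non-zero at $T=\tr\rho_3(\mathrm{Frob}_\ell)$.

\begin{theorem}[Reciprocity law]\label{recip}
There is a constant $c\neq0$ with the following property. For each $Q$ not containing $\ell$ there exist:
\begin{itemize}
\item a direct sum $H$ of representations $V_f(-m-1)$, for eigenforms $f\in S_m(K_Q)$, with a stable lattice $H^\circ$;
\item a cocycle $\kappa:G_{S\cup Q}\to\Hom(H^\circ,\Wt^\circ)$ defining a crystalline extension $\mathcal{E}$ of $H$ by $\Wt$;
\item a Hecke equivariant map $\Theta:S_m(K_Q)\to\Fil^dD(H)\cap(H^\circ\otimes\Acris)$.
\end{itemize}
If $\widetilde\Theta$ is the unique lift of $\Theta$ to $\Fil^dD(\mathcal{E})$, then
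\[w(f)=\varphi^2\widetilde\Theta(f)-\varphi\widetilde\Theta(T_pf)+p^d\widetilde\Theta(f)\]
lies in $D(\Wt)$, and $\lambda(w(f))=c\,P(r(T_\ell)f)$.
\end{theorem}

\subsection{Proof of the reciprocity law}
\emph{Step 1: the extension.} Let $H\subset\rmH^3(X,\VV)$ be the sum of the spaces in (b) for the lifts $\Theta(f)$. Let $H^\circ$ be its intersection with the image of integral cohomology. By the $q$-expansion principle and (d), $\Theta$ becomes integral after multiplication by a constant depending only on the weights. We rescale it accordingly.

The irreducible representation $\Wt$ has the jump $m-m_1-m_2-1$. By (a), the map $\rmH^2(X,\VV)\to\Wt$ is therefore zero. As $Y^2$ is affine, the relative cohomology of $(X,Y^2)$ pushes out to an extension of the integral group $\rmH^3(X,\VV)$ by $\Wt^\circ$.

Its restriction to the torsion submodule $\mathcal{T}$ is an element of $\Hom_{G_\QQ}(\mathcal{T},\Wt/\Wt^\circ)$. By (c), this group is killed by the resultant of the spinor Hecke polynomial at $\ell$ and the Frobenius polynomial of $\Wt$. After pullback by this Hecke operator, the extension descends to $\rmH^3/\mathcal{T}$. Restriction to $H^\circ$ gives $\kappa$.

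The resultant acts on $H$ as a fixed unit times $r(T_\ell)$. It thus remains to prove $\lambda(w(f))=cP(f)$ for the extension before pullback. We may assume that $f$ is an eigenform, with $T_pf=af$. Put $R_a(X)=X^2-aX+p^d$. This polynomial kills $\varphi$ on $D(V_f(-m-1))$, so $w(f)\in D(\Wt)$.

\emph{Step 2: rigid cohomology.} Igusa's cusp form $\chi_{12}$ restricts to $12$ times the product of the two discriminant forms. Let $\mathcal{U}\subset X_{\mathbf{F}_p}$ be the ordinary locus with the zeros of $\chi_{12}$ removed. It is affine, being the complement of an ample divisor in the minimal compactification. Its preimage in $Y^2$ is $(Y^{\mathrm{ord}})^2$. Let $C^\bullet$ be the overconvergent de Rham complex of $\VV$ on $\mathcal{U}$, with differential $\nabla$. The canonical subgroup gives a Frobenius $\varphi$ on $C^\bullet$, and the trace gives a left inverse $\psi$.

By \cite{Chi}, applied to the Kuga family, both $\rmH^3(C^\bullet)$ and the cokernel of $\rmH^2_{\mathrm{dR}}(X,\VV)\to\rmH^2(C^\bullet)$ have weights at least $d$. But $\gamma$ has weight $d-1$. Hence $\lambda\iota^*$ vanishes on $\rmH^2(C^\bullet)$, and $\lambda$ extends uniquely to a $\gamma$-eigenfunctional on the relative $\rmH^3$.

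For $\omega\in C^3$, let $\Lambda(\omega)$ be the value of this extension on the relative cocycle $(\omega,0)$. With a suitable sign convention,
\begin{equation}\label{Lam}
\Lambda(\nabla\beta)=\lambda(\iota^*\beta),\qquad\Lambda\varphi=\gamma\Lambda,\qquad\lambda(w(f))=R_a(\gamma)\Lambda(\Theta(f)).
\end{equation}

\emph{Step 3: depletion.} On the Igusa tower of $\mathcal{U}$ there are commuting derivations $\theta_i=q_i\,d/dq_i$ for $i=0,1,2$. The limits $e_i=\lim_j\theta_i^{(p-1)p^j}$ are idempotents, and $\varphi\psi=\prod(1-e_i)$. In the canonical basis, differentiation along $\theta_0$ is $\theta_0+N_0$, where $N_0$ is nilpotent and is induced by $\omega_1\mapsto\eta_2$, $\omega_2\mapsto\eta_1$.

Let $\mathsf{h}$ be contraction with $\theta_0$ followed by $(\theta_0+N_0)^{-1}$. By Cartan's formula it is a contracting homotopy on the image of $e_0$. Both $e_0$ and $\mathsf{h}$ commute with the diagonal torus of $\mathrm{GL}_2(\ZZ_p)$, so after restriction their values descend to $(Y^{\mathrm{ord}})^2$. Put $\Psi(\omega)=\lambda(\iota^*\mathsf{h}e_0\omega)$. We claim that this is defined for all $\omega\in C^3$, and that
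\begin{equation}\label{Psi}
\Psi(\omega)=\Lambda((1-\gamma\psi)\omega).
\end{equation}

Both sides vanish on $\varphi C^3$. Since $\varphi$ is bijective on $\rmH^3(C^\bullet)$, we may take $\omega=\nabla\beta$. Then $\iota^*\mathsf{h}e_0\omega$ differs from $\iota^*e_0\beta$ by an exact form. The forms $\iota^*(1-e_0)\beta$ and $\iota^*\varphi\psi\beta$ have the same coefficients at exponents divisible by $p$, and $\lambda$ sees only those. So $\Psi(\omega)=\lambda(\iota^*\beta)-\gamma\lambda(\iota^*\psi\beta)$, which proves \eqref{Psi}.

Now take $\omega=\Theta(f)$, with coefficients $a(n_1,n_0,n_2)$. On classical forms $\psi=p^{-d}U_p$. So the $\psi^i\omega$ span a finite-dimensional space, on which the eigenvalues of $\psi$ have absolute value $p^{-d/2}$. By \eqref{Psi}, the series $\sum_i\gamma^i\Psi(\psi^i\omega)X^i$ is a rational function with value $\Lambda(\omega)$ at $X=1$. On $q$-expansions $\mathsf{h}$ commutes with $\varphi$. Therefore $\gamma^i\Psi(\psi^i\omega)=\lambda(Z_i)$, where
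\[Z_i=\sum_{\val(n_0)=i}\ \sum_{j\geq0}n_0^{-j-1}\,\mathrm{br}\bigl((-N_0)^ja(n_1,n_0,n_2)\bigr)\,q_1^{n_1}q_2^{n_2}.\]

\emph{Step 4: evaluation.} The reduction of $Z_i$ to weight $(k_1,k_2)$ is a theta series. Its coefficient function is a rational function $\Xi(\xi',\zeta')$ of bidegree $(2m_1,2m_2)$, restricted to $\val(n_0)=i$. Expand it locally as a convergent sum of products and apply Lemma \ref{theta} in each variable. Only the values on $\det\xi'=\det\zeta'=0$ matter, and there the terms involving $\theta_1$ or $\theta_2$ vanish.

We therefore need only the coefficient of $\omega_1^{2m_1}\omega_2^{2m_2}$. By comparing torus weights, it involves only $j=m-1-m_1-m_2$ and the monomial $z_1^{m_3+m_1-m_2}z_2^{m_3-m_1+m_2}$ of $\mathsf{P}$. Let $\xi'$ and $\zeta'$ have parameters $(a,a')$ and $(b,b')$. Then
\[\bar\xi'v=\pm\det(v,a)a',\qquad\bar\zeta'v=\pm\det(v,b)b',\qquad n_0=\pm\det(a,b)\det(a',b').\]
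Substitution gives
\[\Xi(\xi',\zeta')=c'\,f(x)(F_m(a,b,\cdot))\cdot f^B(y)(F_{m_3}(a',b',\cdot)),\]
where $c'$ depends only on the weights.

We check that $c'\neq0$. Let $\VV^{\mathrm{top}}$ be the last Hodge step of a fibre of $\VV$. We must show that the coefficient of $\omega_1^{2m_1}\omega_2^{2m_2}$ in $\mathrm{br}\circ\exp(N_0)$ is non-zero on $\VV^{\mathrm{top}}$. The Lagrangian $\exp(N_0)\langle\omega_1,\omega_2\rangle$ is the graph of $\omega_1\mapsto\eta_2$, $\eta_1\mapsto\omega_2$. Its orbit under $\mathrm{SL}_2\times\mathrm{SL}_2$ is open, so $\mathrm{br}\circ\exp(N_0)$ is non-zero on $\VV^{\mathrm{top}}$. This map is equivariant for the stabilizer $\mathrm{SL}_2$. For that group, our coefficient is the tensor product of a highest and a lowest weight vector. It therefore generates the dual of the fibre of $\calS$, and $c'\neq0$ follows.

Replacing a primitive $\xi'$ by $p^e\xi'$ raises $\val(n_0)$ by $e$ and multiplies its contribution to $\lambda$ by $t_1^{2e}$. The same holds for $\zeta'$ with $t_2$. Hence, for a constant $c''\neq0$,
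\[\sum_i\lambda(Z_i)X^i=c''\sum_{f',f''}\frac{\sum_iJ_i(f',f'',f)X^i\cdot\sum_iJ_i(f',f'',f^B)X^i}{(1-t_1^2X)(1-t_2^2X)},\]
where the last series is formed with $Q=\emptyset$. By Lemma \ref{tree}, the value at $X=1$ is
\[\frac{c''P(f)}{1-p^{-m}at_1t_2+pt_1^2t_2^2}=\frac{c''p^dP(f)}{R_a(\gamma)},\]
where $a$ is again the $T_p$-eigenvalue. With \eqref{Lam} this proves the theorem.\qed

\section{Taylor--Wiles families}
\subsection{Patching}
Call $g\in G_S$ a \emph{Taylor--Wiles element} if $\chi(g)=1$, the eigenvalues of $\rho_3(g)$ are distinct, and $1$ is not an eigenvalue of $g$ on $V(\triplef)$. With $a_i=\tr\rho_i(g)$, the last condition says that
\[\epsilon(g)=4+a_1a_2a_3-a_1^2-a_2^2-a_3^2\neq0.\]
Fix such elements $g_1,\dots,g_n$. For $\nu\geq1$ choose sets $Q_\nu$ of distinct primes $q_{i,\nu}\equiv1\bmod p^\nu$ whose Frobenius elements tend to $g_i$.

Fix a non-principal ultrafilter; all limits in $\nu$ are taken along it. Let $A=\calO[[X_0,\dots,X_n]]$, with maximal ideal $\mathfrak{m}$. A sequence of $A$-modules is \emph{patched} by taking its ultraproduct modulo $\mathfrak{m}^j$, and then the inverse limit over $j$.

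Let $\calG$ be the ultraproduct of the groups $G_{S\cup Q_\nu}$. Its representations and cochains are always understood to be patched from continuous ones. Since $\#Q_\nu$ is fixed, the minimal complexes computing cohomology have bounded ranks. So the cohomology of $\calG$ is computed by perfect complexes compatible with base change. The Euler characteristic formula and the vanishing of the sum of local invariants pass to the limit; compare \cite[\S2]{Sw1}. Let $\sigma_i\in\calG$ be given by generators of tame inertia at $q_{i,\nu}$ which map to a fixed generator of $\ZZ_p(1)$.

Let $c$ be a large integer. A point $x$ of the open unit polydisc has weight $m=m_3+p^cx_0$, where $u^m$ means $u^{m_3}\langle u\rangle^{p^cx_0}$. We call $x$ \emph{classical} if $m$ is a sufficiently large integer congruent to $m_3$ modulo $p-1$. The coordinates $x_1,\dots,x_n$ are unrestricted, so classical points are Zariski dense near $0$. We shrink the polydisc freely by increasing $c$.

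\begin{proposition}\label{family}
There are $\alpha\in A$ and $\rho:\calG\to\mathrm{GL}_2(A)$ of determinant $\chi$, specializing to $\alpha_3$ and $\rho_3$ at $0$, with the following properties. Write $V_x$ for the specialization of $\rho$ at $x$.
\begin{enumerate}
\item $\tr\rho(\sigma_i)=\exp(p^cX_i)+\exp(-p^cX_i)$.
\item For classical $x$ there are $y_\nu\in S_m(K_{Q_\nu})$ with $\lim P(y_\nu)\neq0$. In the limit, $T_p$ acts on $y_\nu$ by $\alpha(x)+p^{2m+1}/\alpha(x)$. For $g\in\calG$, the Hecke operator $\tr(g)$ acts by $\tr\rho_x(g)$.
\item The representation $V_x$ is crystalline for classical $x$. So is every first order deformation of $V_0$ with $X_0=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider overconvergent forms of weight $m$ over $A/p^\nu$, of Iwahori level at $Q_\nu$, on which the diamond operator of $\sigma_i$ acts by $\exp(p^cX_i)$. They patch to a module $\mathbf{S}\cong\mathbf{S}_0[[X_0,\dots,X_n]]$. Every integral Hecke operator is congruent modulo $p^c$ to its value on $\mathbf{S}_0$.

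On $S^\dagger_{m_3}(K)[1/p]$ there is a rank one projector $e_K$ onto $\mu_{f^B}$ which is a norm limit of Hecke operators. This follows from Riesz theory, the control theorem and the irreducibility of $\pi_3^K$ under the Hecke algebra away from $p$.

On oriented edges of the tree at $q$ we have $U_qf(x,y)=\sum_{z\sim y}f(y,z)-f(y,x)$. Thus $U_q^2-1$ factors through two copies of the spherical forms. Choose an eigenvalue $b_i$ of $\rho_3(g_i)$. Let $F_i(U)$ be the multiple of $(U-b_i)(U^2-1)$ with $F_i(b_i^{-1})=1$. Then $e_K\prod F_i(U_{q_i})$ is a rank one projector on $\mathbf{S}_0[1/p]$, with image spanned by
\[f_0=\textstyle\prod_i(U_{q_i}-b_i)\mu_{f^B}.\]
Approximate this projector closely by a Hecke operator $T$, and take $c$ large. Iterating $T\mapsto3T^2-2T^3$ gives an idempotent on $\mathbf{S}[1/p]$. Its image is free of rank one, with a generator $f^\dagger$ as close to $f_0$ as we wish.

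Modulo $\mathfrak{m}^j$ the coefficients become trivial at finite level. So the Galois pseudocharacter of forms of weight two acts on $\mathbf{S}$, and it commutes with $T$. This pseudocharacter and $U_p$ act on $f^\dagger$ by scalars in $A$. Since $\rho_3$ is absolutely irreducible, after shrinking we obtain $\rho$. Its matrix entries are fixed linear combinations of translates of its trace. Local-global compatibility gives (1).

For (2), specialize $f^\dagger$ at $x$ and restrict it to polynomials. An Iwahori structure at $q$ is a line $l$ in $\mathbf{F}_q^2$, and a $K_Q$-structure is a pair of distinct lines $l_1,l_2$. Sum over $l\neq l_1,l_2$, and lift to characteristic zero to get $y_\nu$.

Where $\det(a,b)$ is a unit, $F_m$ is close in the analytic norm to $F_{m_3}$ times the characteristic function of distinct triples. So $\lim P(y_\nu)$ is close to the integral $\Delta$ of Lemma \ref{tree} formed with $f_0$. Inclusion-exclusion over three distinct lines gives the factor
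\[a_1a_2a_3-a_1^2-a_2^2-a_3^2+2(q+1)\]
at $q$. The term involving $b_i$ is divisible by $q-1$. The integral is thus $\prod\epsilon(g_i)$ times its value for $Q=\emptyset$. That value is non-zero by Lemma \ref{tree}(3), whose proof is linear in $f'\otimes f''$, and by the choice of $f^B$.

For (3), in both cases $f^\dagger$ has non-zero restriction to polynomials at the closed point. Suppose an element of the group ring kills the representations of all classical forms of the given weight and level. Then all its translates have trace zero, so it kills $\rho$ modulo any given power of $p$, for almost all $\nu$. Thus $\rho$ is a limit of subquotients of crystalline lattices with bounded jumps. Such a limit is crystalline by Berger's theorem \cite{Ber}.
\end{proof}

\subsection{Limits of diagonal cycle classes}
Put $M_x=W\otimes V_x$. We regard $\lambda$ also as a functional on $D(W)$.

\begin{proposition}\label{limit}
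Let $x$ be classical and near $0$, and put $d=2m+1$. Then $V_x(-m-1)$ has jumps $0,d$ and Frobenius eigenvalues $\alpha(x),p^d/\alpha(x)$. There is a class $\kappa_x\in\rmH^1(\calG,M_x)$, crystalline at $p$, whose logarithm in $D(W)\otimes(D(V_x)/\Fil^0)$ is not killed by $\lambda$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{recip} to each $Q_\nu$. Write $\widetilde\Theta=(b,\Theta)$, where $b$ has values in $\Wt\otimes\Fil^d\Bp$. For $g\in G_{\QQ_p}$ we have
\begin{equation}\label{b}
(1-g)b(f)=\kappa(g)\Theta(f),\qquad p^db=w+\varphi bT_p-\varphi^2b.
\end{equation}

\emph{The maps $b$ and $w$ are bounded independently of $\nu$.} By Tate's theorem, $\Wt\otimes\Fil^d/\Fil^j$ has no $\rmH^0$ or $\rmH^1$. So the first equation and the open mapping theorem bound $b$ modulo $\Fil^j$ by a constant $C_j$. The norm $\varepsilon_j$ of $\varphi$ on $\Fil^j\Acris$ tends to $0$, and
\[\|\varphi b\|\leq\max(C_j,\varepsilon_j\|b\|).\]
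The space $D(\Wt)$ injects into $\Wt\otimes\Bp/\Fil^d$. So the second equation gives $\|w\|\leq C\|\varphi b\|$, and then $\|b\|\leq C'\|\varphi b\|$. It suffices to take $j$ with $C'\varepsilon_j<1$.

Consequently $w_\infty=\lim w(y_\nu)$ exists. We have $\lambda(w_\infty)\neq0$ by the reciprocity law and Proposition \ref{family}(2).

\emph{The local limit.} Put $a=\alpha(x)+p^d/\alpha(x)$. Let $D_a$ be the filtered module with basis $\omega,\varphi\omega$, relation $R_a(\varphi)\omega=0$, jumps $0,d$ and $\Fil^d=E\omega$. It is weakly admissible, hence admissible \cite{CF}. We claim that
\[0\to V_a\to\Fil^d\Bp\xrightarrow{R_a(\varphi)}\Bp\to0\]
is exact, where $V_a$ is the representation with $D(V_a)=D_a^\vee$.

Elements of $\Acris$ are series in Fontaine's elements $t^{\{j\}}$ with coefficients in $\mathrm{A}_{\inf}$ \cite[5.2]{Fon}. On the $j$-th coefficient, $\varphi-\beta$ acts as $p^j\varphi-\beta$, whose cokernel is killed by $\beta$. So $R_a(\varphi)$ is surjective on $\Bp$. By the fundamental exact sequence for $V_a$ and \cite[5.3.7]{Fon}, its kernel maps onto $\Bp/\Fil^d$ with kernel $V_a$. This proves the claim.

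View $\Theta(y_\nu)$ as a map $H^{\circ\vee}\to\Fil^d\Acris$. Its composite with $R_a(\varphi)$ tends to $0$. By the open mapping theorem these maps converge to a $G_{\QQ_p}$-equivariant map $\jmath$ from the ultraproduct of the $H^{\circ\vee}$ to $V_a$.

Choose $b_\infty\in\Wt\otimes\Fil^d\Bp$ with $R_a(\varphi)b_\infty=w_\infty$. In the same way, $b(y_\nu)-b_\infty$ converges to an element of $\Wt\otimes V_a$. By \eqref{b}, the class $\jmath_*\kappa$ is represented by $(1-g)b_\infty$. This is, up to sign, the Bloch--Kato exponential of the homomorphism $\omega\mapsto R_a(\varphi)^{-1}w_\infty$.

The inverse exists for the following reason. By purity, $\alpha_3$ times a Frobenius eigenvalue of $W$ is never in $p^\ZZ$, and this remains true for $\alpha(x)$ near $0$. The exponential is injective for the same reason. Hence $\lambda(\log\jmath_*\kappa)\neq0$.

\emph{The global class.} On $H^\vee(-m)$ the operator $g+\chi(g)g^{-1}$ is the Hecke operator $\tr(g)$. Divide the ultraproduct by the common kernel of the maps $\jmath\circ g$, for $g\in\calG$, and invert $p$. By Proposition \ref{family}(2), the quotient is killed by the characteristic polynomials of $V_x(m)$. By \cite{BLR} it is a sum of copies of $V_x(m)$. There are finitely many, since four translates of $\jmath$ separate points.

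Thus $\jmath_*\kappa=\sum_i\jmath_{i*}\kappa_i$ at $p$, with $\kappa_i\in\rmH^1(\calG,M_x)$ and local maps $\jmath_i:V_x(m)\to V_a$. The $\kappa_i$ are crystalline, again by \cite{Ber}. Some $\jmath_i$ is non-zero. So $V_x(m)$ and $V_a$ share a jump and a Frobenius eigenvalue, and they have the same determinant. This proves the first assertion. By functoriality of the logarithm, one of the $\kappa_i$ serves as $\kappa_x$.
\end{proof}

\subsection{Local conditions}
By purity, the local cohomology of $M$ vanishes at $v\in S\setminus\{p\}$, and is concentrated in degree $1$ at $p$. It also vanishes at the Taylor--Wiles primes. These properties persist near $0$. So the groups $\rmH^1(\QQ_p,M_x)$ form a vector bundle of rank $\dim M$, with a non-degenerate symmetric pairing.

\begin{proposition}\label{local}
Near $0$ this bundle has Lagrangian subbundles $L^\bal$ and $L^\unb$, meeting in a subbundle $L^0$ of corank $1$ in each, such that:
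\begin{enumerate}
\item $L^\bal_0=\rmH^1_f(\QQ_p,M)$;
\item for classical $x$, $L^\unb_x=\rmH^1_f(\QQ_p,M_x)$, and $L^0_x$ is the kernel of $\lambda\circ\log$;
\item $L^\bal_0$ and $L^\unb_0$ are stable under $\mathrm{End}_{G_{\QQ_p}}(V_3)$, and both bundles are constant along any trivialized first order deformation of $V_3|_{G_{\QQ_p}}$ with $X_0=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use $(\varphi,\Gamma)$-modules $\mathbf{D}(\cdot)$ over the Robba ring. Their cohomology is perfect and commutes with base change \cite{KPX}. Let $\mathcal{R}(\delta)$ be the rank one module with $\delta(p)=\alpha$ and $\delta(u)=u^{m+1}$ on units. The space $\Hom(\mathcal{R}(\delta_x),\mathbf{D}(V_x))$ has dimension $1$ at $0$. It is non-zero at classical points, by Proposition \ref{limit}. So the first differential of the minimal complex computing it vanishes identically. We obtain a map $\mathcal{R}(\delta)\to\mathbf{D}(\rho)$ which is non-zero at every point near $0$. It is saturated at $0$ and at classical points, because the slope is small.

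Let $\mathbf{D}^+\subset\mathbf{D}(W)$ be the saturated submodule corresponding to $\ker\lambda$. Define $L^\unb$ and $L^0$ as the images of $\rmH^1(\mathbf{D}(W)\otimes\mathcal{R}(\delta))$ and $\rmH^1(\mathbf{D}^+\otimes\mathcal{R}(\delta))$.

At $0$ and at classical points, no Frobenius eigenvalue of these modules or of their quotients lies in $p^\ZZ$. For a crystalline module with this property, $\rmH^0$ and $\rmH^2$ vanish, and there is a functorial exact sequence \cite{Nak}
\[0\to D/\Fil^0D\xrightarrow{\exp}\rmH^1\to\Fil^0D\to0.\]
So $L^\unb$ is a Lagrangian subbundle, and $L^0$ has corank $1$ in it. Let $L^\bal$ be the other Lagrangian containing $L^0$.

At a classical point all jumps of $\mathbf{D}(W)\otimes\mathcal{R}(\delta_x)$ are negative. This gives (2). At $0$ exactly one of them, namely $m_1+m_2-m_3$, is non-negative, because the weights are balanced. By Lemma \ref{lambda} it does not occur in $\mathbf{D}^+\otimes\mathcal{R}(\delta_0)$. Thus $\rmH^1_f(\QQ_p,M)$ contains $L^0_0$ and differs from $L^\unb_0$. This gives (1). Finally, (3) holds because the $\alpha_3$-eigenline is unique and its eigenvalue is simple.
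\end{proof}

\section{The Bloch--Kato conjecture for the triple product motive}
\subsection{Selmer groups in the family}
For $?\in\{\bal,\unb,0\}$, let $\Sel^?_x\subset\rmH^1(\calG,M_x)$ be the preimage of $L^?_x$. We have $\rmH^1(\calG,M)=\rmH^1(G_S,M)$ and $\Sel^\bal_0=\rmH^1_f(\QQ,M)$.

Near $0$ the global complex lies in degrees $1$ and $2$, and the two ranks differ by $\frac12\dim M$. So for $?\in\{\bal,\unb\}$ there is a square matrix $\mathsf{D}^?$ of analytic functions with
\[\ker\mathsf{D}^?(x)=\Sel^?_x,\qquad\mathsf{D}^?(0)=0.\]
The same description holds at points with values in $E[\varepsilon]/\varepsilon^2$.

Let $x$ be classical. The class $\kappa_x$ lies in $\Sel^\unb_x$ but not in $\Sel^0_x$. Every element of $\Sel^\bal_x$ is orthogonal to it at $p$, and so lies in $\Sel^0_x$. Hence
\begin{equation}\label{ineq}
\dim\Sel^\unb_x\geq\dim\Sel^\bal_x+1\qquad\text{for classical }x.
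\end{equation}

At $0$, Poitou--Tate duality shows that the global classes in $(L_0^0)^\perp$ map onto an isotropic line of the hyperbolic plane $(L_0^0)^\perp/L_0^0$. So one of $\Sel^\bal_0$ and $\Sel^\unb_0$ contains the other with codimension $1$. Let $\Sigma$ be the larger one. By Lemma \ref{summands}, its projection to the summands which are not large has dimension at most $1$.

\subsection{Choice of the auxiliary primes}
For a Taylor--Wiles element $g$, let $h(g)\in\ad$ be the traceless part of $\rho_3(g)$. Let $\Gamma\subset G_S$ be the kernel of $\rho_1\oplus\rho_2\oplus\rho_3$. For $\gamma_1,\gamma_2\in\Gamma$, define an alternating form on $\Sigma$ by
\begin{equation}\label{form}
\mathsf{B}(s,z)=\langle h(g)s(\gamma_1),z(\gamma_2)\rangle-\langle h(g)s(\gamma_2),z(\gamma_1)\rangle.
\end{equation}

\begin{lemma}\label{span}
The forms \eqref{form} span all alternating forms on $\Sigma$.
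\end{lemma}
\begin{proof}
We first show that the $h(g)$ span $\ad$. Let $\mathbf{G}$ be the Zariski closure of $G_S/\Gamma$. Every crystalline character of $\mathrm{Gal}(\QQ(\mu_{p^\infty})/\QQ)$ is a power of $\chi$. So the image of $\ker\chi$ is dense in the determinant one subgroup $\mathbf{G}_1$.

The group $\mathbf{G}$ contains the scalars by purity, and the Hodge--Tate cocharacter by Sen's theorem. Hence $\mathbf{G}_1$ contains a torus with weights $\pm1$ on each $V_i$. It also contains $\sqrt{-1}$ times complex conjugation. This element, and a general element of the torus, satisfy the open conditions defining Taylor--Wiles elements. So the span of the $h(g)$ is a subrepresentation containing their traceless parts. If $f_3$ has no CM, then $\ad$ is irreducible. If it has CM, these two traceless parts lie in its two irreducible summands.

The Lie algebra of $G_S/\Gamma$ acts semisimply on $M$ without invariants, so $\rmH^1(G_S/\Gamma,M)=0$. Write $M=\bigoplus M_i$, and let $\Sigma_i$ be the projection of $\Sigma$ to $\rmH^1(G_S,M_i)$. Since $M$ is multiplicity free, the evaluations at elements of $\Gamma$ span $\bigoplus\Hom(\Sigma_i,M_i)$.

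Suppose $\xi\in\wedge^2\Sigma$ is killed by all the forms \eqref{form}. Then
\[(l\wedge l')(\xi)\,\langle ha,a'\rangle=0\]
for all $l\in\Sigma_i^\vee$, $l'\in\Sigma_j^\vee$, $a\in M_i$, $a'\in M_j$ and $h\in\ad$. By Lemma \ref{summands}, every component of $\xi$ involving a large summand vanishes. What remains lies in the exterior square of a space of dimension at most $1$. So $\xi=0$.
\end{proof}

Choose triples $(g,\gamma_1,\gamma_2)$, at least two in number, whose forms span. We apply \S4 to the list containing, for each triple, the two elements $g$ and $g'=g[\gamma_1,\gamma_2]$. Let $\sigma,\sigma'$ be the corresponding inertia generators.

A tangent vector at $0$ with $X_0=0$ gives a cocycle $e:\calG\to\ad$. The matrix $e(\sigma)$ commutes with $\rho_3(g)$. By Proposition \ref{family}(1), it is $h(g)$ times a non-zero multiple of the coordinate belonging to $\sigma$. Let $\mathfrak{t}$ be the space of tangent vectors with $e(\sigma)=-e(\sigma')$ for every triple. Writing $e(\sigma)=c_\sigma h(g)$, put $\mathsf{B}_e=\sum c_\sigma\mathsf{B}$, summed over the triples. The map $e\mapsto\mathsf{B}_e$ from $\mathfrak{t}$ to the alternating forms on $\Sigma$ is surjective.

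\begin{proposition}\label{first}
Let $e\in\mathfrak{t}$ and $?\in\{\bal,\unb\}$. The kernel of the derivative of $\mathsf{D}^?$ along $e$ lies in the radical of $\mathsf{B}_e$ on $\Sel^?_0$.
\end{proposition}
\begin{proof}
We first show that $e$ is locally trivial at $S$. Every cocycle $G_S\to\ad(1)$ takes the same value at $g$ and $g'$, so its local pairings with $e$ at the auxiliary primes cancel. By Poitou--Tate duality, $e$ agrees at $S$ with a class in $\rmH^1(G_S,\ad)$. That class is crystalline at $p$ by Proposition \ref{family}(3), and finite elsewhere by purity.

Now $\rmH^1_f(\QQ,\ad)=0$ by \cite[Theorem 5.4]{NT}. This theorem applies to forms without CM, and to forms with CM by a field not contained in $\QQ(\mu_{p^\infty})$. One of these holds because $p\nmid N$. So the class is zero.

Let $s,z\in\Sel^?_0$. Define $[\ ,\ ]:M\times M\to\ad(1)$ by $\tr(h[a,a'])=\langle ha,a'\rangle$. The class of $[s\cup z]$ is locally trivial. Away from $p$ this holds because $s$ is. At $p$ it follows from local duality and Proposition \ref{local}(3). The vanishing just quoted and Poitou--Tate duality give a cochain $b$ on $G_S$ with $db=[s\cup z]$. From this equation,
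\begin{equation}\label{comm}
\tr\bigl(h(g)(b(g')-b(g))\bigr)=\tr\bigl(h(g)b([\gamma_1,\gamma_2])\bigr)=-\mathsf{B}(s,z).
\end{equation}

Suppose that $s$ lies in the kernel of the derivative. Then it lifts to a Selmer cocycle $s+\varepsilon s'$, with $ds'=-e\cup s$. The cochain
\[y=\langle s'\cup z\rangle-\tr(e\cup b)\]
is a $2$-cocycle with values in $E(1)$. Changing $e$ by a coboundary, and $s'$ accordingly, does not change its class. At $v\in S$ we may therefore assume that $e$ vanishes. Then $s'$ is a local cocycle, which for $v=p$ lies in $L^?_0$ by Proposition \ref{local}(3). So the invariant of $y$ at $v$ is zero.

At the prime belonging to $g$, the cocycle relation gives $s'(\sigma)=(g-1)^{-1}e(\sigma)s(g)$. Up to a fixed sign, the invariant there is
\[y(\sigma,g)-y(g,\sigma)=\langle(g-1)^{-1}e(\sigma)s(g),z(g)\rangle-\tr(e(\sigma)b(g)).\]
The first term cancels against the one for $g'$, since $s$ and $z$ take the same values at $g$ and $g'$. By \eqref{comm}, the sum of all the invariants is $\pm\mathsf{B}_e(s,z)$. This sum is zero.
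\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{summands} it suffices to show that $\Sel^\bal_0=0$.

By \eqref{ineq} and the density of classical points, $\det\mathsf{D}^\unb$ vanishes identically. If $\dim\Sel^\unb_0$ were even, some $\mathsf{B}_e$ would be non-degenerate on it. The derivative of $\mathsf{D}^\unb$ along $e$ would then be invertible, by Proposition \ref{first}, which is impossible. So $\dim\Sel^\unb_0$ is odd and $\dim\Sel^\bal_0$ is even.

On a space of odd dimension, the alternating forms of corank greater than $1$ form a cone which is empty or has codimension $3$. Hence a general plane $\mathfrak{p}\subset\mathfrak{t}$ has two properties over $\overline{\QQ}_p$:
\begin{itemize}
\item for every non-zero $e\in\mathfrak{p}$, the form $\mathsf{B}_e$ has corank $1$ on $\Sel^\unb_0$;
\item for some $e\in\mathfrak{p}$, the form $\mathsf{B}_e$ is non-degenerate on $\Sel^\bal_0$.
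\end{itemize}
Restrict the family to the points $(x_0,e)$ with $e\in\mathfrak{p}$, and apply Proposition \ref{first}. By the first property, the submaximal minors of the linear part of $\mathsf{D}^\unb(0,e)$ have no common zero with $e\neq0$. Therefore
\begin{equation}\label{small}
\dim\Sel^\unb_{(0,e)}\leq1\qquad\text{for all small }e\neq0.
\end{equation}
By the second property, $\det\mathsf{D}^\bal(0,e)$ is not identically zero.

Suppose that $\Sel^\bal_0\neq0$. Then $\det\mathsf{D}^\bal(0,e)$ is a function of two variables vanishing at the origin. So it has a zero $e_*\neq0$ as small as we wish. Choose a line through $e_*$ on which it is not identically zero. By Weierstrass preparation along this line, $\det\mathsf{D}^\bal$ has zeros $(x_0,e)$ for all small $x_0$, with $e\to e_*$ as $x_0\to0$.

Choose $x_0$ so that these points are classical. By \eqref{ineq}, the matrix $\mathsf{D}^\unb$ has corank at least $2$ at each of them. It then has corank at least $2$ at $(0,e_*)$, contradicting \eqref{small}. Hence $\rmH^1_f(\QQ,V(\triplef))=0$.\qed

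\medskip
Corollary \ref{cube} follows from the decomposition $V_f^{\otimes3}(-1)=\Sym^3V_f(-1)\oplus V_f^{\oplus2}$.

\begin{thebibliography}{Wang}
\bibitem[Bei]{Bei} A. Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).
\bibitem[Ber]{Ber} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).
\bibitem[BFS]{BFS} S. B\"ocherer, M. Furusawa, R. Schulze-Pillot, \emph{On the global Gross--Prasad conjecture for Yoshida liftings}, in Contributions to automorphic forms, geometry, and number theory, 2004.
\bibitem[BLR]{BLR} N. Boston, H. Lenstra, K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[CD]{CD} F. Castella, K. T. Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
\bibitem[Chi]{Chi} B. Chiarellotto, \emph{Weights in rigid cohomology}, Ann. Sci. \'ENS 31 (1998).
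\bibitem[Col]{Col} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).
\bibitem[CE]{CE} R. Coleman, B. Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. 310 (1998).
\bibitem[CF]{CF} P. Colmez, J.-M. Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).
\bibitem[DR]{DR} H. Darmon, V. Rotger, \emph{Diagonal cycles and Euler systems I}, Ann. Sci. \'ENS 47 (2014).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Le corps des p\'eriodes $p$-adiques}, Ast\'erisque 223 (1994).
\bibitem[GS]{GS} M. Greenberg, M. Seveso, \emph{Triple product $p$-adic $L$-functions for balanced weights}, arXiv:1506.05681.
\bibitem[HK]{HK} M. Harris, S. Kudla, \emph{On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, 2004.
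\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{Hida families and $p$-adic triple product $L$-functions}, arXiv:1705.02717.
\bibitem[IP]{IP} A. Ichino, K. Prasanna, \emph{Cycles for Rankin--Selberg $L$-functions, I: automorphic periods}, arXiv:2608.00807.
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Lan]{Lan} K.-W. Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory 6 (2012).
\bibitem[Liu1]{Liu1} Y. Liu, \emph{Hirzebruch--Zagier cycles and twisted triple product Selmer groups}, arXiv:1511.08176.
\bibitem[Liu2]{Liu2} Y. Liu, \emph{Bounding cubic-triple product Selmer groups of elliptic curves}, arXiv:1511.08268.
\bibitem[LZ]{LZ} D. Loeffler, S. Zerbes, \emph{$p$-adic $L$-functions and diagonal cycles for $\mathrm{GSp}(4)\times\mathrm{GL}(2)\times\mathrm{GL}(2)$}, arXiv:2011.15064; see also arXiv:2011.15098.
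\bibitem[Nak]{Nak} K. Nakamura, \emph{Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu 13 (2014).
\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pra]{Pra} D. Prasad, \emph{Trilinear forms for representations of $\mathrm{GL}(2)$ and local $\epsilon$-factors}, Compos. Math. 75 (1990).
\bibitem[Sw1]{Sw1} N. Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.
\bibitem[Sw2]{Sw2} N. Sweeting, \emph{On the Bloch--Kato conjecture for some four-dimensional symplectic Galois representations}, arXiv:2503.19226.
\bibitem[Wang]{Wang} H. Wang, \emph{Arithmetic level raising on triple product of Shimura curves and Gross--Schoen diagonal cycles I: Ramified case}, arXiv:2004.00555.
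\bibitem[Wei]{Wei} R. Weissauer, \emph{Endoscopy for $\mathrm{GSp}(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. 1968, Springer, 2009.
\bibitem[Yo]{Yo} H. Yoshida, \emph{Siegel's modular forms and the arithmetic of quadratic forms}, Invent. Math. 60 (1980).
\end{thebibliography}
\end{document}
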